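\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\forces}{\Vdash}
\newcommand{\bV}{{\bf V}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\gb}{{\mathfrak b}}
\newcommand{\gd}{{\mathfrak d}}
\newcommand{\rest}{{\restriction}}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\Lim}{Lim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
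\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Layer Cake, or the cofinality of $\cov(\cM)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The subject of this paper is the inequality
\[(\circledast^{\rm BJ})\qquad \add(\cM)\leq\cf(\cov(\cM)).\]
We show that it is not provable in ZFC, which answers a question of
Bartoszy\'nski and Judah. If $\kappa$ is a singular cardinal of uncountable
cofinality and $\mu<\kappa$ is regular and uncountable, then some ccc forcing
notion forces $\add(\cM)=\cov(\cN)=\non(\cM)=\mu$ and $\cov(\cM)=\kappa$.
Hence $\cf(\cov(\cM))$ may lie below all the characteristics in Cicho\'n's
diagram except $\add(\cN)$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\cM$ and $\cN$ be the ideals of meager and of null sets of reals. We are
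concerned with the inequality
\begin{enumerate}
\item[$(\circledast^{\rm BJ})$]\qquad $\add(\cM)\leq\cf(\cov(\cM))$.
\end{enumerate}
The covering number $\cov(\cM)$ may be singular, as one sees by adding
$\aleph_{\omega_1}$ Cohen reals to a model of GCH. Two restrictions on its
cofinality were found in the 1980s.

\begin{theorem}
\label{known}
\begin{enumerate}
\item (See \cite{Mi82})\quad $\cf(\cov(\cM))>\omega$.
\item (See \cite{BI89})\quad $\cf(\cov(\cM))\geq\add(\cN)$.
\end{enumerate}
\end{theorem}

The cofinalities of $\non(\cM)$ and $\cof(\cM)$ are easily seen to be at least
$\add(\cM)$. Bartoszy\'nski and Judah asked whether the same holds for
$\cov(\cM)$, that is, whether \ref{known}(2) can be improved to
$(\circledast^{\rm BJ})$; see \cite{BJ95a} and \cite[\S 5.1]{BJ95}. As far as
we know, the question has remained open. We prove that the answer is negative
(Theorem \ref{main}). For instance, it is consistent that
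\[\add(\cM)=\cov(\cN)=\aleph_2\quad\mbox{ and }\quad
\cov(\cM)=\aleph_{\omega_1}.\]
So $\add(\cN)$ cannot be replaced in \ref{known}(2) by any other
characteristic from Cicho\'n's diagram.

Our covering comes from $\aleph_{\omega_1}$ eventually different reals, each
of which takes care of a part of the universe, its {\em memory}. Fewer of them
should always leave some Cohen real uncovered. However, any $\aleph_1$ of these
Cohen reals have to be dominated, and the dominating reals have to be covered
too. Memory will therefore not be transitive: an eventually different real
remembers a dominating real, but not all the Cohen reals which it dominates.
We must show that too little about those Cohen reals leaks through.

For this we use the idea behind the $\mathcal F$--sweet forcing notions of
Ros{\l}anowski and Shelah \cite{RS01}. If the variable parts of conditions
$p_n$ are pushed to places which a fixed condition meets only finitely often,
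then one condition can force that infinitely many $p_n$ are in the generic
filter. In \cite{RS01} a spread family does the pushing. Here it is done by
automorphisms of the iteration.

At the coordinates which cannot be pushed away we take limits along a finitely
additive measure. This technique is due to Shelah \cite{Sh00}, who used it,
together with non-transitive memory, to show that $\cov(\cN)$ may have
countable cofinality. Limits of conditions for eventually different reals were
developed in \cite{GMS16} and \cite{KST19}; see \cite{CMU24} for a general
theory. Automorphisms of finite support iterations are used for another
preservation problem in \cite{GKMS21}. The additional difficulty in our
situation is that the memories need not be closed under limits. We overcome it
by a free set argument of Kuratowski \cite{Ku51}, which shows that the limits
are available for {\em some automorphic image} of the given sequence.

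Section 2 describes the iteration, and Section 3 shows that it is sweet up to
a symmetry. In Section 4 we compute the cardinal characteristics.
\medskip

\noindent{\bf Notation}\qquad For undefined terms, and for the inequalities of
Cicho\'n's diagram, see \cite{BJ95}. In forcing, $p\leq q$ means that
{\em $q$ is stronger than $p$}. Names carry dots, and $\dot G$ is the name for
the generic filter.

\begin{notation}
\label{nota}
\begin{enumerate}
\item The length of a sequence $s$ is $\lh(s)$, and $s\trianglelefteq s'$ says
that $s$ is an initial segment of $s'$. ``Almost all'' means ``all but
finitely many''.
\item A {\em measure} is a finitely additive probability measure on
$\mathcal P(\omega)$ which vanishes on finite sets.
\item A set $A\subseteq\omega$ is {\em periodic} if it is a union of residue
classes modulo some $M>0$. Its {\em density} is then $|A\cap M|/M$.
\end{enumerate}
\end{notation}

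We use two classical facts from \cite[Chapter 2]{BJ95}. First,
$\add(\cM)=\min\{\gb,\cov(\cM)\}$. Second, $\cov(\cM)$ is the least size of a
set $Y\subseteq\omega^\omega$ such that no $c\in\omega^\omega$ agrees
infinitely often with every member of $Y$.

\section{A symmetric iteration}

Fix a singular cardinal $\kappa$ with $\theta=\cf(\kappa)>\omega$, and a
regular uncountable $\mu<\kappa$. Choose strictly increasing sequences of
cardinals $\langle\nu_\alpha:\alpha<\theta\rangle$ and
$\langle\sigma_\alpha:\alpha<\theta\rangle$ such that
\[\mu\leq\nu_0,\qquad \sup_{\alpha<\theta}\nu_\alpha=\kappa,\qquad
2^\kappa\leq\sigma_0,\qquad \sigma_\alpha^{\aleph_0}=\sigma_\alpha,\]
and let $\sigma=\sup_{\alpha<\theta}\sigma_\alpha$. Since $\theta>\omega$, we
have $\nu_\alpha^{+\omega}<\kappa$ and $\sigma^{\aleph_0}=\sigma$.

\begin{definition}
\label{blocks}
\begin{enumerate}
\item Fix pairwise disjoint sets $T_\alpha$ of size $\nu_\alpha^{+\omega}$
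(for $\alpha<\theta$). Their union $T$ has size $\kappa$, and its elements are
called {\em addresses}. A {\em label} is a set $\ell\subseteq T$ such that
$|\ell\cap T_\alpha|\leq\nu_\alpha$ for all $\alpha<\theta$. Note that a union
of at most $\mu$ labels is a label.
\item {\em Blocks}, with their {\em stages} and labels, are listed in the
following table. Here $\ell$ is a label, $\zeta<\sigma$, $\xi<\mu$ and
$t\in T$.
\[\begin{array}{c|c|c|l}
\mbox{block}&\mbox{stage}&\mbox{label}&\mbox{purpose}\\ \hline
({\sf C},\ell,\zeta)&0&\ell&\mbox{Cohen reals}\\
({\sf H},\xi,\ell)&\xi&\ell&\mbox{increasing }\gb\\
({\sf R},\xi,\ell)&\xi&\ell&\mbox{increasing }\cov(\cN)\\
({\sf E},\xi,t)&\xi&\{t\}&\mbox{eventually different reals}
\end{array}\]
The {\em coordinates} of a block $b$ are the pairs $(b,m)$ with $m<\omega$.
They inherit the stage and the type (${\sf C},{\sf H},{\sf R}$ or ${\sf E}$)
of $b$.
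\item A {\em change of addresses} is a permutation $\tau$ of $T$ which moves
finitely many points and preserves each $T_\alpha$. It acts on blocks by
replacing $\ell$ with $\tau[\ell]$ and $t$ with $\tau(t)$. Let $\Gamma$ be the
group of all permutations of coordinates of the form
\[\pi(b,m)=(\tau b,\rho_b(m)),\]
where $\tau$ is a change of addresses, each $\rho_b$ is a permutation of
$\omega$, and $\rho_b(m)=m$ for almost all pairs $(b,m)$. If $\tau$ is the
identity, we call $\pi$ a {\em shuffle}. If every $\rho_b$ is the identity, we
write $\tau$ for $\pi$.
\item Fix a partition of $\omega$ into infinite sets $I_{n,s}$ (for $n<\omega$
and $s\in\omega^{<\omega}$).
\end{enumerate}
\end{definition}

\begin{definition}
\label{iter}
By recursion on $\xi\leq\mu$ we define a forcing notion $\bP_\xi$ and a
$\bP_\xi$--name $\dot\Xi_\xi$ for a measure. For $\xi<\mu$ we also define
layers $N_{\xi,\alpha}$ (for $\alpha<\theta$) and memories $X_b$ (for blocks
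$b$ of stage $\xi$).
\smallskip

\noindent(A) {\bf A condition} in $\bP_\xi$ is a finite function $p$ whose
domain consists of coordinates of stages below $\xi$, such that for
$a=(b,m)\in\dom(p)$:
\begin{itemize}
\item $p(a)=(s^p_a,F^p_a)$, where $s^p_a\in\omega^{<\omega}$ (the {\em stem})
and $F^p_a\subseteq X_b$ is finite,
\item if $a$ has type ${\sf R}$, then $|F^p_a|<2^{\lh(s^p_a)}$.
\end{itemize}
The restriction of $p$ to the stages below $\eta$ is $p\rest\eta$. The
condition with domain $\{a\}$ and value $(s,F)$ is $[a,s,F]$. We put
\[\loss(p)=\sum\big\{|F^p_a|\cdot 2^{1-\lh(s^p_a)}: a\in\dom(p)
\mbox{ has type }{\sf R}\big\}.\]
We say that $p$ is {\em $n$--placed} if $m\in I_{n,s^p_a}$ for every
$a=(b,m)\in\dom(p)$.
\smallskip

\noindent(B) {\bf The order} is given by: $p\leq q$ if and only if for every
$a\in\dom(p)$, say of stage $\eta$, we have $a\in\dom(q)$,
$s^p_a\trianglelefteq s^q_a$, $F^p_a\subseteq F^q_a$, and
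\[q\rest\eta\forces_{\bP_\eta}s^q_a(k)\notin\dot x(k)\qquad\mbox{whenever }
\dot x\in F^p_a\mbox{ and }\lh(s^p_a)\leq k<\lh(s^q_a).\]

\noindent(C) {\bf Names.} A {\em $\xi$--name} is a sequence
$\dot x=\langle g_k:k<\omega\rangle$, where $g_k$ maps a maximal antichain of
$\bP_\xi$ into the countable family of finite or periodic subsets of $\omega$.
It names the sequence for which each $r\in\dom(g_k)$ forces
$\dot x(k)=g_k(r)$. We say that $\dot x$
\begin{itemize}
\item is {\em finite-valued}, if all values of each $g_k$ are finite,
\item has {\em width $m$}, if all values of each $g_k$ have size at most
$2^{m(k+1)}$,
\item is {\em thin}, if all values of each $g_k$ are periodic of density at
most $2^{-k}$.
\end{itemize}
A real $y\in\omega^\omega$ is identified with
$\langle\{y(k)\}:k<\omega\rangle$, so reals have names of width $0$.

Supports are defined hereditarily. The set $\supp(p)$ consists of the blocks
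of the coordinates in $\dom(p)$ and of the members of $\supp(\dot x)$ for
$\dot x\in\bigcup_aF^p_a$. The set $\supp(\dot x)$ is the union of $\supp(r)$
for $r\in\bigcup_k\dom(g_k)$. By $\lab(p)$ and $\lab(\dot x)$ we denote the
union of the labels of all blocks in the respective support.

The action of $\pi\in\Gamma$ is hereditary as well:
$\dom(\pi p)=\pi[\dom(p)]$,
\[(\pi p)(\pi a)=(s^p_a,\{\pi\dot x:\dot x\in F^p_a\}),\qquad
\pi\dot x=\langle g_k\circ\pi^{-1}:k<\omega\rangle.\]

\noindent(D) {\bf Limits.} For each sequence
$\bar x=\langle\dot x_n:n<\omega\rangle$ of $\xi$--names of a common width $m$
and each $l<\omega$, fix a $\xi$--name $\dot z=\Lim_{\xi,l}(\bar x)$ such that
for all $k$
\[\forces_{\bP_\xi}\dot z(k)=\big\{v<\omega:\dot\Xi_\xi(\{n:v\in\dot x_n(k)\})
>2^{-l-k-1}\big\}.\]
The measures on the right, summed over any finite set of $v$'s, give at most
$2^{m(k+1)}$. So $\dot z$ has width $m+l+1$.
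\smallskip

\noindent(E) {\bf Layers.} The sets $N_{\xi,\alpha}$ consist of $\xi$--names,
and every $\xi$--name belongs to one of them. Each $N_{\xi,\alpha}$ has size
at most $\sigma_\alpha$ and is closed under $\Gamma$ and under all the
operations $\Lim_{\xi,l}$.
\smallskip

\noindent(F) {\bf Memories.} If $b$ has type ${\sf C}$, then $X_b=\emptyset$.
Otherwise $X_b$ consists of
\begin{itemize}
\item all finite-valued $\xi$--names $\dot x$ with $\lab(\dot x)\subseteq\ell$,
if $b=({\sf H},\xi,\ell)$,
\item all thin $\xi$--names $\dot x$ with $\lab(\dot x)\subseteq\ell$, if
$b=({\sf R},\xi,\ell)$,
\item all $\dot x\in N_{\xi,\alpha}$ which have some width and satisfy
$t\notin\lab(\dot x)$, if $b=({\sf E},\xi,t)$ and $t\in T_\alpha$.
\end{itemize}

\noindent(G) {\bf Measures.} It is forced that
$\dot\Xi_\eta\subseteq\dot\Xi_\xi$ for $\eta<\xi$. For each block $b$ of stage
$\xi$, the following are forced by $\bP_{\xi+1}$ (all sequences are taken from
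$\bV$).
\begin{enumerate}
\item[$(\alpha)$] Let $b$ have type ${\sf E}$, let $a$ be a coordinate of $b$,
and let $\bar x=\langle\dot x_n:n<\omega\rangle$ be a sequence of members of
$X_b$ of a common width. Suppose that $\dot z=\Lim_{\xi,l}(\bar x)$ belongs to
$X_b$. If $[a,s,\{\dot z\}]\in\dot G$, then
\[\dot\Xi_{\xi+1}(\{n:[a,s,\{\dot x_n\}]\in\dot G\})\geq 1-2^{-l}.\]
\item[$(\beta)$] For $n<\omega$ let $w_n$ be an $n$--placed condition which
uses only coordinates of $b$ and has loss at most $\varepsilon$. Then
\[\dot\Xi_{\xi+1}(\{n:w_n\in\dot G\})\geq 1-\varepsilon.\]
\end{enumerate}
Finally, we let $\bP=\bP_\mu$.
\end{definition}

\begin{remark}
\label{rem}
\begin{enumerate}
\item This is a finite support iteration. Its $\xi$th iterand $\bQ_\xi$
consists of the conditions using only coordinates of stage $\xi$, ordered as
in (B) with the names evaluated. In particular a $\xi$--name is also a
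$\xi'$--name for $\xi'>\xi$.
\item Suppose that finitely many conditions have equal stems at common
coordinates. Their {\em join} is obtained by uniting the domains and, at each
coordinate, the sets of names. If the join obeys the bound for type ${\sf R}$,
then it is their least upper bound. So it belongs to a generic filter if they
all do.
\item No invariance under $\Gamma$ is required of the names $\dot\Xi_\xi$.
\end{enumerate}
\end{remark}

The next two propositions are proved along with the recursion, and they show
that it can be carried out.

\begin{proposition}
\label{basic}
Let $\xi\leq\mu$.
\begin{enumerate}
\item Let $a=(b,m)$ have stage below $\xi$. Every condition in $\bP_\xi$ has
extensions $q$ with arbitrarily long $s^q_a$, and with any given
$\dot x\in X_b$ in $F^q_a$. For each $\varepsilon>0$ the conditions of loss
less than $\varepsilon$ are dense in $\bP_\xi$.
\item $\bP_\xi$ is ccc, and there are at most $\sigma$ conditions and
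$\xi$--names. Their supports are countable, so $\lab(p)$ and $\lab(\dot x)$
are labels.
\item Each $\pi\in\Gamma$ is an automorphism of $\bP_\xi$. The name
$\pi\dot x$ depends only on the restriction of $\pi$ to the coordinates of the
blocks in $\supp(\dot x)$. If $\tau$ is the change of addresses underlying
$\pi$, then $\lab(\pi\dot x)=\tau[\lab(\dot x)]$.
\item If $\xi<\mu$, then layers as in (E) exist, and $\pi[X_b]=X_{\tau b}$ for
all blocks $b$ of stage $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)\quad We may assume that $a\in\dom(p)$. Let $\eta$ be the stage of $a$ and
$k=\lh(s^p_a)$. Strengthen $p\rest\eta$ to decide $\dot x(k)$ for all
$\dot x\in F^p_a$. The union of these sets is finite or has density at most
$|F^p_a|2^{-k}<1$, so the stem can be prolonged. Once it is long enough, a new
name can be added.

For the last assertion use induction on $\xi$. Let $\eta$ be the largest stage
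occurring in $\dom(p)$. Prolong the stems of stage $\eta$ until they contribute
less than $\varepsilon/2$ to the loss. Then apply the inductive hypothesis,
with $\varepsilon/2$, to the restriction of the resulting condition to $\eta$.
\smallskip

\noindent(2)\quad Among uncountably many conditions of loss less than $1$
there are, by the $\Delta$--system lemma, two with equal stems at common
coordinates. Both satisfy $|F_a|<2^{\lh(s_a)-1}$ at coordinates of type
${\sf R}$, so their join is a condition. The rest follows by induction, as
there are $\sigma$ blocks and $\sigma^{\aleph_0}=\sigma$.
\smallskip

\noindent(3)\quad This is immediate from (3) and (4) at the earlier stages.
\smallskip

\noindent(4)\quad By (2) and (3), the $\Gamma$--orbit of a name has size at
most $\kappa$. Write the set of $\xi$--names as a union of $\theta$ sets, the
$\alpha$th of size at most $\sigma_\alpha$. Close each of them, in $\omega_1$
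steps, under $\Gamma$ and the operations $\Lim_{\xi,l}$. The bound on the size
is kept since $\sigma_\alpha^{\aleph_0}=\sigma_\alpha\geq\kappa$. The equality
$\pi[X_b]=X_{\tau b}$ follows from (3) and the invariance of the layers.
\end{proof}

\begin{proposition}
\label{measures}
The names $\dot\Xi_\xi$ can be chosen as required in \ref{iter}(G).
\end{proposition}

\begin{proof}
Start with any measure. At a limit stage, extend the union of the earlier
measures to all subsets of $\omega$.

At a successor stage $\xi+1$ we use the compactness of the space of finitely
additive probability measures on $\mathcal P(\omega)$. Suppose we are given
$\delta>0$, finitely many subsets of $\omega$ from $\bV^{\bP_\xi}$, finitely
many instances of $(\alpha)$ whose hypotheses hold, and finitely many instances
$\langle w^i_n:n<\omega\rangle$, $\varepsilon_i$ (for $i<i^*$) of $(\beta)$. It
is enough to find a finite set $u\subseteq\omega$ whose normalized counting
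measure, up to an error $\delta$, agrees with $\Xi_\xi$ on the given sets and
satisfies the given inequalities.

We argue by density in $\bQ_\xi$, working in $\bV^{\bP_\xi}$. Let
$r\in\bQ_\xi$ be stronger than the conditions $[a,s,\{\dot z\}]$ from our
instances of $(\alpha)$. For each of these instances let
\[B=\{n:s^r_a(k)\notin x_n(k)\mbox{ whenever }\lh(s)\leq k<\lh(s^r_a)\}.\]
For such $k$ we have $s^r_a(k)\notin z(k)$. Hence
$\Xi_\xi(B)\geq 1-\sum_k2^{-l-k-1}=1-2^{-l}$.

Call $n$ {\em occupied} if $m\in\bigcup_sI_{n,s}$ for some $(b,m)\in\dom(r)$.
Only finitely many $n$ are occupied. The given sets and the sets $B$ generate a
finite algebra whose atoms of positive measure are infinite. So there is a
finite set $u$ of unoccupied numbers, with $|u|>i^*/\delta^2$, whose normalized
counting measure is within $\delta$ of $\Xi_\xi$ on that algebra. We now
extend $r$.

For each instance of $(\alpha)$ and each $n\in u\cap B$, add $\dot x_n$ to
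$F^r_a$. The result is stronger than $[a,s,\{\dot x_n\}]$, so these instances
are taken care of.

Next consider the conditions $w^i_n$ for $n\in u$. Their domains are disjoint
from $\dom(r)$. Conditions with different $n$ have disjoint domains, and
conditions with the same $n$ have equal stems at common coordinates. In blocks
not of type ${\sf R}$ we simply add their join.

In blocks of type ${\sf R}$ proceed as follows, independently for each
$n\in u$. Take $L$ larger than the lengths of all stems of the $w^i_n$ and
such that $2^L$ exceeds the total number of their names. Let $M$ be a common
period of the sets $x(k)$, for these names $\dot x$ and $k<L$. At each
coordinate involved, prolong the stem to length $L$ by entries chosen uniformly
at random below $M$. Say that $w^i_n$ {\em survives} if, at each of its
coordinates, all the new entries avoid the sets given by its names. Since the
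names are thin, this fails with probability at most
\[\sum_{a\in\dom(w^i_n)}\ \sum_{k\geq\lh(s_a)}|F_a|\,2^{-k}=\loss(w^i_n)
\leq\varepsilon_i,\]
where $(s_a,F_a)=w^i_n(a)$. Attach the names of the survivors to the new stems.
The resulting condition is stronger than every survivor.

By Chebyshev's inequality, for a fixed $i$ the probability that fewer than
$(1-\varepsilon_i-\delta)|u|$ of the $w^i_n$ survive is at most
$1/(4|u|\delta^2)$. By the choice of $u$, some outcome is good for all $i$ at
once. It gives the required extension of $r$.
\end{proof}

For a coordinate $a=(b,m)$ let $\dot c_a$ name the union of the stems at $a$ of
the conditions in $\dot G$. By \ref{basic}(1), $\dot c_a$ names a member of
$\omega^\omega$, and
\begin{enumerate}
\item[$(\boxtimes)$] if $\dot x\in X_b$, then
$\forces_\bP$ ``$\dot c_a(k)\notin\dot x(k)$ for almost all $k$''.
\end{enumerate}

\section{Sweetness up to a symmetry}

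Clause \ref{iter}(G)$(\alpha)$ helps only when the limit belongs to the memory
of the block $({\sf E},\xi,t)$. The limit always lies in the right layer, but
its label may contain $t$. We will change addresses to prevent this. The tool
is the following form of Kuratowski's argument \cite{Ku51}.

\begin{proposition}
\label{free}
Let $\chi_1<\dots<\chi_h$ and $\lambda_j<\chi_j$ be infinite cardinals, and let
$|U_j|=\chi_j$. For $\bar u\in\prod_jU_j$ let $Z_j(\bar u)$ be a set of size at
most $\lambda_j$ which does not depend on $u_j$. Then there is $\bar u$ such
that $u_j\notin Z_j(\bar u)$ for all $j$.
\end{proposition}

\begin{proof}
Choose $u_h,u_{h-1},\dots,u_1$ in this order. When $u_{j+1},\dots,u_h$ are
fixed, the union of the sets $Z_j(\bar u)$ over all values of
$u_1,\dots,u_{j-1}$ has size less than $\chi_j$. Pick $u_j\in U_j$ outside it.
\end{proof}

\begin{definition}
\label{inner}
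Let $S\subseteq T$.
\begin{enumerate}
\item A block and its coordinates are {\em inner} if the label of the block is
included in $S$, and {\em outer} otherwise. The restrictions of a condition $p$
to the inner and to the outer coordinates are $p^{\rm in}$ and $p^{\rm out}$.
\item $\Gamma_S$ is the group of shuffles which fix all inner coordinates.
\item Let $p\in\bP$ and let $\bar\pi=\langle\pi_n:n<\omega\rangle$ be a
sequence in $\Gamma_S$. A sequence of conditions
$\langle r_n:n_0\leq n<\omega\rangle$ is {\em $(p,\bar\pi)$--spread} if for
every $n\geq n_0$:
\begin{enumerate}
\item[(a)] $r_n^{\rm in}=\pi_n(p^{\rm in})$,
\item[(b)] $r_n^{\rm out}$ is $n$--placed,
\item[(c)] the domains of $r_n$ and $p$ meet the same blocks, and the
restrictions of $r_n$ and $p$ to any one block have the same loss.
\end{enumerate}
\end{enumerate}
\end{definition}

Note that $\Gamma_S$ fixes every name $\dot x$ with $\lab(\dot x)\subseteq S$.
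This applies to all names in the memories of inner blocks of types ${\sf H}$
and ${\sf R}$. It does not apply to type ${\sf E}$.

In the next theorem it is important that one condition $q$ serves all spread
sequences.

\begin{theorem}
\label{sweet}
Let $S$, $p$, $\bar\pi$ be as in \ref{inner}, with $\loss(p)<1/2$. Then there
are a change of addresses $\tau$ and a condition $q\in\bP$ such that
\begin{enumerate}
\item[$(\oplus)$] if $\langle r_n:n_0\leq n<\omega\rangle$ is
$(p,\bar\pi)$--spread, then $q$ forces that $\tau r_n\in\dot G$ for infinitely
many $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A$ be the set of inner coordinates of type ${\sf E}$ in $\dom(p)$, and let
\[K=\{(a,\dot x):a\in A,\ \dot x\in F^p_a\}.\]
Fix $l$ with $|K|\cdot 2^{-l}<1/2$. Write $\xi(a)$ for the stage of $a$.

\begin{claim}
\label{cl1}
There is a change of addresses $\tau$ such that for every $(a,\dot x)\in K$,
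with $a=(b,m)$, the name
\[\dot z^\tau_{a,\dot x}=\Lim_{\xi(a),l}(\langle\tau\pi_n\dot x:n<\omega
\rangle)\]
belongs to $X_{\tau b}$.
\end{claim}

\begin{proof}[Proof of the claim]
List without repetitions the addresses $t_1,\dots,t_h$ of the blocks of the
members of $A$, so that $t_j\in T_{\alpha_j}$ and
$\alpha_1\leq\dots\leq\alpha_h$. (If $A=\emptyset$, take the identity.) The
cardinals $\chi_j=\nu_{\alpha_j}^{+j}$ strictly increase. Choose pairwise
disjoint sets $U_j\subseteq T_{\alpha_j}\setminus\lab(p)$ with $|U_j|=\chi_j$.
For $\bar u\in\prod_jU_j$ let $\tau_{\bar u}$ be the product of the disjoint
transpositions $(t_j\ u_j)$.

Let $(a,\dot x)\in K$ and let $t_j$ be the address of the block of $a$. By
\ref{iter}(F),
\[\lab(\pi_n\dot x)=\lab(\dot x)\subseteq\lab(p)\setminus\{t_j\}.\]
So $(t_j\ u_j)$ fixes every block in $\supp(\pi_n\dot x)$. By \ref{basic}(3),
the sequence $\langle\tau_{\bar u}\pi_n\dot x:n<\omega\rangle$ does not depend
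on $u_j$, and therefore neither does its limit. Put
\[Z_j(\bar u)=T_{\alpha_j}\cap\bigcup\big\{\lab(\dot z^{\tau_{\bar u}}_{a,
\dot x}):(a,\dot x)\in K,\mbox{ the block of $a$ has address }t_j\big\}.\]
This set has size at most $\nu_{\alpha_j}<\chi_j$ and does not depend on $u_j$.
Take $\bar u$ from \ref{free} and let $\tau=\tau_{\bar u}$.

If $(a,\dot x)\in K$ and $a$ belongs to $b=({\sf E},\xi,t_j)$, then
$\tau b=({\sf E},\xi,u_j)$. The name $\dot z^\tau_{a,\dot x}$ has a width, it
lies in $N_{\xi,\alpha_j}$ by \ref{iter}(E), and its label omits $u_j$. So it
belongs to $X_{\tau b}$.
\end{proof}

Fix such a $\tau$. Let $q$ be obtained from $\tau(p^{\rm in})$ by changing its
value at $\tau a$, for each $a\in A$, to
\[\big(s^p_a,\{\dot z^\tau_{a,\dot x}:\dot x\in F^p_a\}\big).\]
By the claim, $q$ is a condition. Let $\langle r_n:n_0\leq n<\omega\rangle$ be
$(p,\bar\pi)$--spread, let $G\subseteq\bP$ be generic with $q\in G$, and let
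$\Xi=\dot\Xi_\mu[G]$. The condition $\tau r_n$ is the join of the following
pieces.
\begin{itemize}
\item Its restrictions to the coordinates $\tau a$, where $a$ is inner and
either $a\notin A$ or $F^p_a=\emptyset$. Here $\tau r_n$ agrees with $q$,
because $\pi_n$ fixes the names in $F^p_a$. So these pieces are in $G$.
\item The conditions $[\tau a,s^p_a,\{\tau\pi_n\dot x\}]$ for
$(a,\dot x)\in K$. By \ref{iter}(G)$(\alpha)$, for each $(a,\dot x)$ the set of
$n$ for which this piece is not in $G$ has measure at most $2^{-l}$.
\item Its restrictions to the blocks $\tau b$, where $b$ is an outer block met
by $\dom(p)$. They are $n$--placed, since $\tau$ changes neither stems nor
second components of coordinates. Apply \ref{iter}(G)$(\beta)$, using the empty
condition for $n<n_0$. For each $b$, the set of $n$ for which this piece is not
in $G$ has measure at most the loss of the restriction of $p$ to $b$.
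\end{itemize}
By \ref{rem}(2),
\[\Xi(\{n\geq n_0:\tau r_n\in G\})\geq 1-|K|\cdot2^{-l}-\loss(p)>0,\]
so this set is infinite.
\end{proof}

\section{A model in which $(\circledast^{\rm BJ})$ fails}

By the ccc and the regularity of $\mu$, any set of fewer than $\mu$ many
$\mu$--names consists of $\xi$--names for a single $\xi<\mu$.

\begin{proposition}
\label{left}
$\forces_\bP\ \gb=\cov(\cN)=\non(\cM)=\mu$.
\end{proposition}

\begin{proof}
The Cohen reals added at the limit stages form a non-meager set, so
$\gb,\cov(\cN)\leq\non(\cM)\leq\mu$.

Given fewer than $\mu$ many $\xi$--names, let $\ell$ be the union of their
labels. Those which are finite-valued belong to the memory of
$({\sf H},\xi,\ell)$, and those which are thin belong to the memory of
$({\sf R},\xi,\ell)$. Applying $(\boxtimes)$ to sequences of initial segments
of $\omega$, we get $\gb\geq\mu$. Applying it to thin names, and identifying a
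finite set $J$ with the residues modulo $|J|$, we get the following in the
extension.
\begin{enumerate}
\item[$(*)$] Let $J_k$ (for $k<\omega$) be nonempty finite sets. Suppose we are
given fewer than $\mu$ sequences $\langle B_k:k<\omega\rangle$ with
$B_k\subseteq J_k$, each satisfying $|B_k|\leq 2^{-k}|J_k|$ for almost all $k$.
Then there is $\langle z_k:k<\omega\rangle\in\prod_kJ_k$ such that, for each of
these sequences, $z_k\notin B_k$ for almost all $k$.
\end{enumerate}

It remains to deduce $\cov(\cN)\geq\mu$ from $(*)$ and $\gb\geq\mu$. This is a
version of Bartoszy\'nski's argument with small sets (see
\cite[\S 2.5]{BJ95}). Take fewer than $\mu$ null subsets of $2^\omega$. Each is
included in a set $\bigcap_i\bigcup_{j\geq i}C_j$, where $C_j$ is clopen of
measure at most $2^{-4j}$. As $\gb\geq\mu$, there are $0=n_0<n_1<\dots$ such
that, for each of these sequences and almost all $k$, the sets $C_j$ with
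$j<n_{k+1}$ depend only on the digits below $n_{k+2}$.

Let $J_k=2^{[n_k,n_{k+1})}$. For each of our sequences let
$L_k\subseteq J_k\times J_{k+1}$ be the projection of
$\bigcup\{C_j:n_k\leq j<n_{k+1}\}$. For almost all $k$ its relative size is at
most $2^{n_k}\cdot 2^{1-4n_k}\leq 2^{1-3k}$.

For odd $k$ let $B_k$ be the set of points of $J_k$ at which the section of
$L_k$ or of $L_{k-1}$ has relative size above $2^{-k-2}$. For almost all such
$k$, the relative size of $B_k$ is at most
$2^{k+2}(2^{1-3k}+2^{4-3k})\leq2^{-k}$. Use $(*)$ to choose $z_k$ for odd $k$.

For even $k>0$ let $B_k$ be the union of the section of $L_k$ at $z_{k+1}$ and
the section of $L_{k-1}$ at $z_{k-1}$. For almost all such $k$, its relative
size is at most $2^{-k-3}+2^{-k-1}\leq 2^{-k}$. Use $(*)$ again to choose $z_k$
for even $k$.

Now, for each of our sequences, $(z_k,z_{k+1})\notin L_k$ for almost all $k$.
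Hence the real $\bigcup_kz_k$ lies in none of the given null sets.
\end{proof}

\begin{proposition}
\label{upper}
$\forces_\bP\ \cov(\cM)\leq\kappa$.
\end{proposition}

\begin{proof}
There are $\kappa$ coordinates $a$ of type ${\sf E}$, and for each of them the
reals eventually different from $c_a$ form a meager set. These sets cover
$\omega^\omega$. Indeed, every real has a $\xi$--name $\dot x$ of width $0$ for
some $\xi<\mu$. Choose $\alpha$ with $\dot x\in N_{\xi,\alpha}$, and then
$t\in T_\alpha\setminus\lab(\dot x)$. The name $\dot x$ belongs to the memory
of $({\sf E},\xi,t)$, so $(\boxtimes)$ applies.
\end{proof}

\begin{proposition}
\label{lower}
$\forces_\bP\ \cov(\cM)\geq\kappa$.
\end{proposition}

\begin{proof}
Let $Y$ be a set of fewer than $\kappa$ many $\mu$--names for members of
$\omega^\omega$. It is enough to find a coordinate $a^*$ such that
$\dot c_{a^*}$ is forced to agree infinitely often with every member of $Y$.

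Fix $\beta<\theta$ with $|Y|\leq\nu_\beta$ and let
\[S=\bigcup_{\alpha<\beta}T_\alpha\cup\bigcup_{\dot y\in Y}\lab(\dot y).\]
For $\alpha\geq\beta$ we have $|S\cap T_\alpha|\leq\nu_\alpha$. So we may pick
$t^*\in T_\beta\setminus S$, and
\[\ell^*=\{t^*\}\cup\bigcup_{\alpha\geq\beta}(S\cap T_\alpha)\]
is a label. At most $\sigma_\beta<\sigma$ blocks occur in the supports of names
from the layers $N_{\xi,\alpha}$ with $\xi<\mu$ and $\alpha<\beta$. Choose
$\zeta<\sigma$ so that $b^*=({\sf C},\ell^*,\zeta)$ is not among them, and let
$a^*=(b^*,0)$. Below, ``inner'' and ``outer'' refer to $S$. The block $b^*$ is
outer, since $t^*\notin S$.

\begin{claim}
\label{cl2}
If $b$ is inner and $\dot x\in X_b$, then $b^*\notin\supp(\dot x)$.
\end{claim}

\begin{proof}[Proof of the claim]
If $b$ has type ${\sf H}$ or ${\sf R}$, then all blocks in $\supp(\dot x)$ are
inner. So let $b=({\sf E},\xi,t)$ with $t\in S\cap T_\alpha$. If $\alpha<\beta$,
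then $\dot x\in N_{\xi,\alpha}$ and we use the choice of $\zeta$. If
$\alpha\geq\beta$, then $t$ belongs to the label of $b^*$ but not to
$\lab(\dot x)$.
\end{proof}

Suppose towards a contradiction that $\dot y\in Y$, $k_0<\omega$ and
\[p\forces(\forall k\geq k_0)(\dot c_{a^*}(k)\neq\dot y(k)).\]
By \ref{basic}(1) we may assume that $a^*\in\dom(p)$, that
$k=\lh(s^p_{a^*})\geq k_0$, and that $\loss(p)<1/2$. For $v<\omega$ let $p^v$
be obtained from $p$ by appending $v$ to the stem at $a^*$. Since
$X_{b^*}=\emptyset$, we have $p^v\geq p$, and so $p^v\forces\dot y(k)\neq v$.

Let $D$ be the finite set of coordinates of $b^*$ in $\dom(p)$. Choose shuffles
$\rho_v$ which move only coordinates of $b^*$ and are such that the sets
$\rho_v[D]$ are pairwise disjoint. Put $p_v=\rho_v(p^v)$. By the claim,
\[p_v^{\rm in}=p^{\rm in}\qquad\mbox{for all }v<\omega.\]
Outside $b^*$ all the conditions $p_v$ have the same domains and stems, while
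inside $b^*$ their domains are disjoint. Thus $p_0,\dots,p_n$ assign a single
stem to each coordinate in the union of their domains. So there is
$\pi_n\in\Gamma_S$ such that $(\pi_np_v)^{\rm out}$ is $n$--placed for all
$v\leq n$: within each outer block, send the coordinates with stem $s$ to
distinct coordinates indexed by members of $I_{n,s}$.

Let $\bar\pi=\langle\pi_n:n<\omega\rangle$. For every $v$ the sequence
$\langle\pi_np_v:v\leq n<\omega\rangle$ is $(p,\bar\pi)$--spread. Take $\tau$
and $q$ from \ref{sweet}. As $\lab(\dot y)\subseteq S$, both $\rho_v$ and
$\pi_n$ fix $\dot y$. Therefore
\[\tau\pi_np_v\forces(\tau\dot y)(k)\neq v.\]
By $(\oplus)$, the condition $q$ forces $(\tau\dot y)(k)\neq v$ for every
$v<\omega$. This is impossible, because $\tau\dot y$ is a name for a member of
$\omega^\omega$.
\end{proof}

\begin{theorem}
\label{main}
Let $\kappa$ be a singular cardinal of uncountable cofinality and let
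$\mu<\kappa$ be regular and uncountable. Then some ccc forcing notion forces
\[\add(\cM)=\gb=\cov(\cN)=\non(\cM)=\mu\quad\mbox{ and }\quad
\cov(\cM)=\kappa.\]
If $\cf(\kappa)<\mu$, then $(\circledast^{\rm BJ})$ fails in the extension, and
$\cf(\cov(\cM))$ is smaller than every characteristic in Cicho\'n's diagram
other than $\add(\cN)$.
\end{theorem}

\begin{proof}
Combine \ref{left}, \ref{upper} and \ref{lower} with the equality
$\add(\cM)=\min\{\gb,\cov(\cM)\}$. Cofinalities are preserved by the ccc. Every
characteristic in the diagram other than $\add(\cN)$ is at least
$\min\{\add(\cM),\cov(\cN)\}$.
\end{proof}

The forcing $\bP$ adds $\sigma$ reals. The continuum can be made smaller by
restricting $\bP$ to an elementary submodel, as in \cite[\S 1]{GKMS22}.

\begin{conclusion}
\label{small}
Under GCH, some ccc forcing notion forces
\begin{multline*}
\add(\cN)=\aleph_1<\add(\cM)=\cov(\cN)=\non(\cM)=\aleph_2\\
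<\cov(\cM)=\aleph_{\omega_1}<\gd=2^{\aleph_0}=\aleph_{\omega_1+1}.
\end{multline*}
\end{conclusion}

\begin{proof}
Construct $\bP$ for $\kappa=\aleph_{\omega_1}$ and $\mu=\aleph_2$. Let $\chi$
be a large regular cardinal. Take $W\prec H(\chi)$ of size $\kappa^+$ which
contains the construction and is closed under $\kappa$--sequences. By the ccc,
$\bP\cap W$ is a complete subforcing of $\bP$, and its names for reals are, up
to equivalence, the $\bP$--names for reals which belong to $W$.

Each of the lower bounds for $\gb$, $\cov(\cN)$ and $\cov(\cM)$ says that for
every set of fewer than $\mu$ (or $\kappa$) names there is a name forced to be
in a certain Borel relation to all of them. If the given names are in $W$, then
so is the set of them, and hence so is a witness. The upper bounds for
$\non(\cM)$ and $\cov(\cM)$ are witnessed by sets of at most $\kappa$ names. We
may take these sets in $W$, and then they are subsets of $W$. Their values
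remain witnesses in the smaller extension. Thus $\bP\cap W$ forces the
equalities of \ref{main}, and also $2^{\aleph_0}\leq\kappa^+$.

Finally, $\add(\cN)=\aleph_1$ by \ref{known}(2), and $\gd>\kappa$ because
$\gd\geq\cov(\cM)$ and $\cf(\gd)\geq\gb$.
\end{proof}

\section{Concluding remarks}

The last line of the proof of \ref{small} works in ZFC: if
$(\circledast^{\rm BJ})$ fails, then $\cov(\cM)<\gd$. In that case $\cov(\cM)$
is also singular of uncountable cofinality. So $\aleph_{\omega_1+1}$ is the
least value of the continuum compatible with the failure of
$(\circledast^{\rm BJ})$.

Both parts of \ref{known} leave a trace in the construction. If $\theta=\omega$,
then there are more than $\sigma$ names, and they cannot be divided into
layers. If we tried to increase $\add(\cN)$ by adding blocks of localization
forcing, we would lose \ref{iter}(G)$(\beta)$. One random entry of a stem
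avoids most of any number of small sets, but one entry of a slalom captures
only boundedly many values.

The method does not seem to accommodate arbitrary $\sigma$--centered forcing
notions of size less than $\mu$. A single Hechler real can dominate a family of
functions together with all its images under shuffles, whereas the images of a
centered family of sets need not form a centered family. We do not know the
answer to the following.

\begin{problem}
Is ${\mathfrak p}\leq\cf(\cov(\cM))$ provable in ZFC? In particular, is
${\bf MA}_{\aleph_1}(\sigma\mbox{--centered})$ consistent with
$\cov(\cM)=\aleph_{\omega_1}$?
\end{problem}

\begin{thebibliography}{GKMS22}

\bibitem[BI89]{BI89} T.~Bartoszy\'nski and J.~I. Ihoda (H.~Judah).
On the cofinality of the smallest covering of the real line by meager sets.
{\em J. Symbolic Logic}, 54:828--832, 1989.

\bibitem[BJ95a]{BJ95a} T.~Bartoszy\'nski and H.~Judah.
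On the cofinality of the smallest covering of the real line by meager sets II.
{\em Proc. Amer. Math. Soc.}, 123:1879--1885, 1995.

\bibitem[BJ95]{BJ95} T.~Bartoszy\'nski and H.~Judah.
{\em Set Theory: On the Structure of the Real Line}.
A K Peters, Wellesley, 1995.

\bibitem[CMU24]{CMU24} M.~A. Cardona, D.~A. Mej\'ia and A.~F. Uribe-Zapata.
A general theory of iterated forcing using finitely additive measures.
arXiv:2406.09978.

\bibitem[GKMS21]{GKMS21} M.~Goldstern, J.~Kellner, D.~A. Mej\'ia and S.~Shelah.
Preservation of splitting families and cardinal characteristics of the
continuum. {\em Israel J. Math.}, 246, 2021. arXiv:2007.13500.

\bibitem[GKMS22]{GKMS22} M.~Goldstern, J.~Kellner, D.~A. Mej\'ia and S.~Shelah.
Cicho\'n's maximum without large cardinals.
{\em J. Eur. Math. Soc.}, 24:3951--3967, 2022.

\bibitem[GMS16]{GMS16} M.~Goldstern, D.~A. Mej\'ia and S.~Shelah.
The left side of Cicho\'n's diagram.
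{\em Proc. Amer. Math. Soc.}, 144:4025--4042, 2016.

\bibitem[KST19]{KST19} J.~Kellner, S.~Shelah and A.~R. T\u{a}nasie.
Another ordering of the ten cardinal characteristics in Cicho\'n's diagram.
{\em Comment. Math. Univ. Carolin.}, 60:61--95, 2019.

\bibitem[Ku51]{Ku51} K.~Kuratowski.
Sur une caract\'erisation des alephs.
{\em Fund. Math.}, 38:14--17, 1951.

\bibitem[Mi82]{Mi82} A.~W. Miller.
The Baire category theorem and cardinals of countable cofinality.
{\em J. Symbolic Logic}, 47:275--288, 1982.

\bibitem[RS01]{RS01} A.~Ros{\l}anowski and S.~Shelah.
The yellow cake.
{\em Proc. Amer. Math. Soc.}, 129:279--291, 2001.

\bibitem[Sh00]{Sh00} S.~Shelah.
Covering of the null ideal may have countable cofinality.
{\em Fund. Math.}, 166:109--136, 2000.

\end{thebibliography}

\end{document}
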